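\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\R{\mathbb{R}}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newcommand\ep{\varepsilon}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\Conf{\mathrm{Conf}}
\newcommand\SP{\mathfrak{S}_\Phi}

\begin{document}
\title[Entire solutions with finite mass in the past]{Classification of the entire solutions of reaction-diffusion equations with finite mass in the past}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive ancient solutions of $u_t=\Delta u+f(u)$ in $\R^N$, in any dimension~$N$, whose $L^2$ norm does not tend to infinity as $t\to-\infty$. The state $0$ is assumed to be linearly stable and the ground states to be nondegenerate. No symmetry and no uniform decay are imposed. Every such solution splits in the past into finitely many ground states. If there are at least two, their centers, divided by $\ln|t|$, converge to a packing of equal balls which is a critical point of the moment of inertia. Every critical packing whose contacts are all stressed arises in this way. The solutions made of given ground states form a manifold, which we identify with a space of labelled configurations of points. For the cubic bistable equation, the entire solutions of finite mass are thus the known ones with one bump and, for each $K\ge2$, one connected family of dimension $(N+1)K$.
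\end{abstract}

\maketitle

\section{Introduction and the main results}\label{sec1}

This paper deals with the positive solutions of
\be\label{eq}
u_t=\Delta u+f(u),\ \ t<T,\ \ x\in\R^N,
\ee
where $N\ge1$ and $f\in C^1([0,+\infty))\cap C^2((0,+\infty))$ satisfies, for some $\alpha\in(0,1)$,
\be\label{hypf}
f(0)=0,\quad f'(0)=-1,\quad f''(s)=O(s^{\alpha-1})\ \hbox{ as }s\to0^+.
\ee
Any negative value of $f'(0)$ can be brought to $-1$ by a scaling of $t$ and $x$. The last condition holds if $f$ is $C^2$ up to $0$, and also for $f(s)=-s+s^p$ with $p>1$.

By an {\it ancient solution} we mean a positive classical solution which is bounded in $(-\infty,t_0]\times\R^N$ for each $t_0<T$, the time $T=T(u)\le+\infty$ being maximal. When $f(s)\le0$ for large $s$, as in the bistable case, the ancient solutions are exactly the positive bounded {\it entire} solutions, defined for all $t\in\R$.

\subsection{Solutions with finite mass in the past and ground states}

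A {\it ground state} is a solution of
$$\Delta\phi+f(\phi)=0\hbox{ and }\phi>0\hbox{ in }\R^N,\qquad\phi(x)\to0\hbox{ as }|x|\to+\infty.$$
It is radially symmetric and decreasing about some point~\cite{GNN,LN}, which we always take to be the origin. With $F(s)=\int_0^sf$, the Pohozaev identity gives its energy as
$$E[\phi]:=\int_{\R^N}\Big(\frac{|\nabla\phi|^2}{2}-F(\phi)\Big)=\frac1N\int_{\R^N}|\nabla\phi|^2>0.$$
We call $\phi$ {\it nondegenerate} if the kernel of $-\Delta-f'(\phi)$ in $H^2(\R^N)$ is spanned by $\partial_1\phi,\dots,\partial_N\phi$. The {\it Morse index} of $\phi$ is the number of negative eigenvalues of this operator. It is finite and at least $1$.

Hamel and Ninomiya~\cite{HN} studied the entire solutions such that
\be\label{loc}
u(t,x)\to0\ \hbox{ as }|x|\to+\infty,\ \hbox{ uniformly for }t\le0.
\ee
These are radially symmetric by a theorem of Pol\'a\v{c}ik~\cite{P}. Under a sign condition on $F$, it is proved in~\cite{HN} that they come from the set of ground states and that they eventually vanish, converge to a ground state, or spread. It is also observed there that this picture breaks down without the uniformity in~\eqref{loc}. Indeed, Matano and Pol\'a\v{c}ik~\cite{MP} found on the line an entire solution made of two pulses arriving from $\pm\infty$. The problem is then to find all solutions of this kind. We solve it for the class defined by
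\be\label{mass}
\liminf_{t\to-\infty}\|u(t,\cdot)\|_{L^2(\R^N)}<+\infty.
\ee
This condition restricts how much mass there is in the past, but not where it lies.

\subsection{The main results}

The answer involves packings of balls. Let $K\ge2$ and let $m_1,\dots,m_K$ be positive weights. A {\it packing} is a point $\xi=(\xi_1,\dots,\xi_K)\in(\R^N)^K$ such that $|\xi_i-\xi_j|\ge1$ for $i\neq j$. A {\it contact} is a pair for which equality holds. The packing is {\it balanced} if there are stresses $\omega_{ij}=\omega_{ji}\ge0$, vanishing except at the contacts, such that
\be\label{bal}
m_i\,\xi_i=\sum_{j\neq i}\omega_{ij}\,(\xi_i-\xi_j)\ \hbox{ for all }i.
\ee
It is {\it strictly balanced} if the stresses can be chosen positive at all contacts. The equations~\eqref{bal} are the Lagrange conditions for minimizing the moment of inertia $\sum_im_i|\xi_i|^2$ among packings.

\begin{theorem}\label{th1}
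Assume~\eqref{hypf} and that all ground states are nondegenerate. Let $u$ be an ancient solution satisfying~\eqref{mass}. Then there are $K\ge1$, ground states $\phi_1,\dots,\phi_K$ and $C^1$ curves $x_1(t),\dots,x_K(t)$ such that, as $t\to-\infty$,
\be\label{resol}
u(t,\cdot)-\sum_{i=1}^K\phi_i(\cdot-x_i(t))\to0\ \hbox{ in }H^1(\R^N)\cap L^\infty(\R^N)
\ee
and $E[u(t,\cdot)]\to\sum_iE[\phi_i]$. Moreover,
\begin{enumerate}
\item[(i)] either $K=1$ and $x_1(t)$ converges in $\R^N$,
\item[(ii)] or $K\ge2$,
\be\label{sep}
\min_{i\neq j}|x_i(t)-x_j(t)|=\ln|t|-\frac{N-1}{2}\ln\ln|t|+O(1),
\ee
and the limits
\be\label{shape}
\xi_i=\lim_{t\to-\infty}\frac{x_i(t)}{\ln|t|}
\ee
exist and form a balanced packing for the weights $m_i=E[\phi_i]$.
\end{enumerate}
\end{theorem}

The list $\Phi=(\phi_1,\dots,\phi_K)$, in which repetitions are allowed, is determined by $u$ up to its order. We call it the {\it type} of $u$, and we call $\xi$ the {\it shape} of $u$. Case~(i) corresponds to the solutions that are localized as in~\eqref{loc}. The second theorem describes all the others.

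Let $\cA_\Phi$ be the set of the ancient solutions of type $\Phi$. We write $u_n\to u$ if $u_n(t,\cdot)\to u(t,\cdot)$ in $H^1\cap L^\infty$ for every $t<T(u)$. Let $\Conf_K$ be the set of $K$-tuples of distinct points of $\R^N$, let $J_i$ be the Morse index of $\phi_i$, and let $J=J_1+\dots+J_K$. The group $\SP$ of the permutations preserving $\Phi$ acts freely on $\Conf_K\times\R^{J_1}\times\dots\times\R^{J_K}=\Conf_K\times\R^J$.

\begin{theorem}\label{th2}
Assume~\eqref{hypf}, and let $\Phi$ be any list of $K\ge2$ nondegenerate ground states. Then $\cA_\Phi$ is homeomorphic to
$$\big(\Conf_K\times\R^J\big)/\SP.$$
In particular, it is a nonempty manifold of dimension $NK+J$.
\end{theorem}

The parameters have a concrete meaning. At an early time, one can prescribe the $K$ centers, provided they are far apart, and the components along the $J$ unstable modes, provided they are small. These data determine exactly one solution that stays close to a sum of distant bumps at all earlier times (Proposition~\ref{prop}). Up to a shift in time, there are no other solutions.

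The third theorem is a converse to~\eqref{shape}.

\begin{theorem}\label{th3}
Under the assumptions of Theorem~$\ref{th2}$, and with $m_i=E[\phi_i]$:
\begin{enumerate}
\item[(i)] every strictly balanced packing is the shape of some solution in $\cA_\Phi$;
\item[(ii)] there is a nonempty open subset of $\cA_\Phi$ in which the shape of every solution minimizes the moment of inertia among all packings.
\end{enumerate}
\end{theorem}

For equal weights, the minimizers in~(ii) are the optimal clusters studied in~\cite{GS} for $N=2$ and in~\cite{SHDC} for $N=3$. Stress conditions like~\eqref{bal} also appear in the Morse theory of hard spheres~\cite{BBK}.

\subsection{Comments about the assumptions}

Choose $\eta>0$ such that
\be\label{eta}
f'\le-1/2\ \hbox{ in }[0,2\eta].
\ee
Condition~\eqref{mass} holds as soon as the sets $\{u(t,\cdot)\ge\eta\}$ have bounded measure as $t\to-\infty$. Indeed, $u_t-\Delta u+u/2\le C\,\mathbf 1_{\{u\ge\eta\}}$, and the Duhamel formula then bounds $u(t,\cdot)$ in $L^1\cap L^\infty$. In particular, \eqref{loc} implies~\eqref{mass}.

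Condition~\eqref{mass} cannot be replaced by decay at each fixed time. For a bistable $f$ with negative integral there is no ground state, and yet there are entire solutions which decay at each time and consist of two approaching fronts~\cite{GM}. By Theorem~\ref{th1}, their mass has to tend to infinity in the past.

Nondegeneracy always holds if $N=1$, and it holds in every dimension for the usual models, see Section~\ref{sec2}. Uniqueness of the ground state is not needed. We do not treat degenerate ground states, and we do not decide which of the balanced packings that are not strictly balanced are shapes. We do not discuss the behavior as $t\to+\infty$ either, since it is a question about the Cauchy problem; see~\cite{BJP,HN,R}.

\subsection{Earlier results and ideas of the proofs}

The model for a classification of entire solutions is the work~\cite{HNa} on the Fisher-KPP equation, recently continued in~\cite{GWZ}. In our setting, the closest results are the one-bump theory of~\cite{HN,P} and the two-pulse example of~\cite{MP}. Ancient solutions with several layers were built for the balanced Allen-Cahn equation on the line in~\cite{dPG}. For the damped Klein-Gordon equation, solitary waves of opposite signs separate logarithmically as $t\to+\infty$. This was analyzed for two waves in~\cite{CMYZ} and on the line in~\cite{CMY}, and symmetric configurations were constructed in~\cite{CD}. We also refer to~\cite{JL} for clusters of kinks on the line. To our knowledge, Theorems~\ref{th1}--\ref{th3} are the first description of all solutions with an arbitrary number of bumps in dimension $N\ge2$.

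Several of our tools are borrowed. The splitting along a sequence of times is a concentration-compactness argument, used for parabolic equations in~\cite{F}. The modulation estimates of Section~\ref{sec3} are of the same type as those of~\cite{CMYZ,Ei}. Invariant manifolds near well separated pulses were obtained in~\cite{BLZ,Ei,ZM}. Proposition~\ref{prop} is a statement of this kind, which we prove directly with a cone condition in the spirit of~\cite{MS}.

The main difficulty is that these estimates only say that the centers follow a gradient flow up to a relative error $O(1/\ln|t|)$, and that this flow has no finite limit. We show that in the time $\ln\ln|t|$ the rescaled centers follow a penalized gradient flow of the moment of inertia. Its critical points are not isolated, even modulo rotations (Corollary~\ref{cor3}), and the penalization becomes singular in the limit. We make time a variable of the Lyapunov function, a device related to those of~\cite{CJ,KMP}. This new function is definable in an o-minimal structure, and Kurdyka's inequality~\cite{Ku} gives the convergence in~\eqref{shape}.

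\section{Some corollaries and particular cases}\label{sec2}

When the ground state is unique, a type is just a number $K$ of bumps, and we write $\cA_K$ for $\cA_\Phi$.

\subsection{Dimension $N=1$}

On the line, no assumption other than~\eqref{hypf} is needed.

\begin{corollary}\label{cor1}
Let $N=1$ and assume~\eqref{hypf}. If there is no ground state, then no ancient solution satisfies~\eqref{mass}. Otherwise, the ancient solutions satisfying~\eqref{mass} are those of the sets $\cA_K$, $K\ge1$. For $K\ge2$, the set $\cA_K$ is homeomorphic to $\R^{2K}$, and the ordered centers of each of its elements satisfy
$$x_i(t)=\Big(i-\frac{K+1}{2}\Big)\ln|t|+o(\ln|t|)\ \hbox{ as }t\to-\infty.$$
\end{corollary}

\subsection{Cubic and power functions $f$}

Consider the two model cases
\be\label{models}
f(s)=\frac{s(1-s)(s-\vartheta)}{\vartheta},\ \ 0<\vartheta<\frac12,\qquad\hbox{and}\qquad f(s)=-s+s^p,
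\ee
with $p>1$ and $(N-2)p<N+2$.

\begin{corollary}\label{cor2}
Let $N\ge1$ and let $f$ be as in~\eqref{models}. The ancient solutions satisfying~\eqref{mass} are those of the sets $\cA_K$, $K\ge1$. Up to shifts in $t$ and $x$, the set $\cA_1$ consists of the ground state and two other solutions. For each $K\ge2$, the set $\cA_K$ is a connected manifold of dimension $(N+1)K$.
\end{corollary}

In the cubic case all these solutions are entire, and the two nonstationary elements of $\cA_1$ are the monotone connections described in~\cite[Section~1.4]{HN}.

\subsection{Few bumps and loss of symmetry}

\begin{corollary}\label{cor3}
Let $N\ge2$ and let $f$ be as in~\eqref{models}. The shapes of the elements of $\cA_2$ are exactly the pairs $(-e/2,e/2)$ with $|e|=1$. Those of $\cA_3$ are exactly the chains $(-e,0,e)$, in any order, and the equilateral triangles of side $1$ centered at the origin. If $N=2$, the shapes of the elements of $\cA_6$ include a continuum of pairwise non-congruent packings that have no symmetry.
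\end{corollary}

\noindent{\bf Outline of the paper.} Section~\ref{sec3} collects the estimates on solutions that are close to a sum of distant ground states. Theorem~\ref{th1} is proved in Section~\ref{sec4}, Theorems~\ref{th2} and~\ref{th3} in Section~\ref{sec5}, and the corollaries in Section~\ref{sec6}.

\section{Some preliminary facts}\label{sec3}

We fix a list $\Phi$ of $K\ge1$ nondegenerate ground states and a number $M>0$. The positive constants $c$ and $C$ depend only on $N$, $f$, $\Phi$ and $M$. The norm and the scalar product of $L^2(\R^N)$ are written $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We put $m_i=E[\phi_i]=\|\partial_1\phi_i\|^2$. On $(\R^N)^K$, norms and gradients refer to the scalar product
$$(X,X')=\sum_im_i\,x_i\cdot x_i'.$$

\subsection{The interaction of distant ground states}

Let $h(s)=f(s)+s$. By~\eqref{hypf}, for $s>0$ and $s'\ge0$ in a bounded set,
\be\label{h}
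|h(s)|\le Cs^{1+\alpha},\qquad|h'(s')-h'(s)|\le C\min\big(|s'-s|^\alpha,\,s^{\alpha-1}|s'-s|\big).
\ee
Let $q(r)=r^{-(N-1)/2}e^{-r}$. The radial equation gives the classical asymptotics
\be\label{tail}
\phi_i(y)=A_i\,q(|y|)\big(1+O(|y|^{-1})\big),\quad\nabla\phi_i(y)=-A_i\,q(|y|)\Big(\frac{y}{|y|}+O(|y|^{-1})\Big)
\ee
as $|y|\to+\infty$, with $A_i>0$. It also gives $|\nabla\phi_i|+|D^2\phi_i|\le C\phi_i$ and $\phi_i\le Ce^{-|y|}$ in $\R^N$. The kernel of $(1-\Delta)^{-1}$ behaves at infinity like a positive multiple of $q$. Comparing the two sides of $\phi_i=(1-\Delta)^{-1}h(\phi_i)$ at infinity, we get
\be\label{Bi}
\int_{\R^N}h(\phi_i(y))\,e^{-y_1}\,dy=\kappa_NA_i,
\ee
where $\kappa_N>0$ depends only on $N$. We set $b_{ij}=\kappa_NA_iA_j$.

For $X=(x_1,\dots,x_K)\in\Conf_K$, define $\varphi_i=\phi_i(\cdot-x_i)$, $r_{ij}=|x_i-x_j|$ and
$$U_X=\sum_i\varphi_i,\quad d(X)=\min_{i\neq j}r_{ij},\quad I(X)=\sum_{i<j}b_{ij}\,q(r_{ij}),\quad R=f(U_X)-\sum_if(\varphi_i).$$
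If $K=1$, then $d=+\infty$ and $I=0$. If $K\ge2$, then $I$ is comparable to $q(d)$. We put $\theta=\alpha/4$.

\begin{lemma}\label{lem1}
If $d(X)$ is large enough, then
\be\label{gradI}
cI\le|\nabla I|\le CI,
\ee
\be\label{Rnorm}
\|R\|^2+\big\|\varphi_i\,(f'(U_X)-f'(\varphi_i))\big\|^2\le CI^{1+\theta},
\ee
\be\label{force}
\int_{\R^N}|R|\,\varphi_i\le CI,\qquad\int_{\R^N}R\,\nabla\varphi_i=-\frac{\partial I}{\partial x_i}+O(I/d).
\ee
\end{lemma}

\begin{proof}
We may assume $K\ge2$. The upper bound in~\eqref{gradI} is clear. For the lower bound, join $i$ and $j$ when $r_{ij}\le2d$, and choose one index in each connected component of this graph. Let $V_i=x_i-x_{i^*}$, where $i^*$ is the index chosen in the component of $i$. Then $|V|\le Cd$. In $(\nabla I,V)$, a pair inside a component contributes $b_{ij}r_{ij}q'(r_{ij})\le-b_{ij}\,d\,q(r_{ij})$, and any other pair contributes $O(d\,q(2d))$. Thus $(\nabla I,V)\le-c\,d\,q(d)$, which proves~\eqref{gradI}.

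Write $U=U_X$ and $\Theta=\sum_{j\neq k}\varphi_j\varphi_k\le U^2$. We claim that
\be\label{point}
\begin{gathered}
|R|+\varphi_i\,|f'(U)-f'(\varphi_i)|\le C\Theta^{(1+\alpha)/2},\\
\varphi_i\,\big|R-h'(\varphi_i)(U-\varphi_i)\big|\le C\Theta^{1+\alpha/2}.
\end{gathered}
\ee
At a given point, let $\varphi_j$ be the largest of the $K$ values and let $b=U-\varphi_j$. Then $b\le K\varphi_j$ and $\varphi_jb\le\Theta$. Since $R=h(U)-\sum_kh(\varphi_k)$, \eqref{h} gives
$$|R|\le C\varphi_j^\alpha\,b,\qquad\varphi_i\,|f'(U)-f'(\varphi_i)|\le C\varphi_i(U-\varphi_i)U^{\alpha-1}\le C\Theta U^{\alpha-1}.$$
The first line of~\eqref{point} follows. The left-hand side of the second line is at most $C\varphi_jb^{1+\alpha}$ if $i=j$. It is at most $C(\varphi_j^\alpha b^2+\varphi_jb^{1+\alpha})$ if $i\neq j$, because then $\varphi_i\le b$. Both quantities are bounded by $C(\varphi_jb)^{1+\alpha/2}$, and the claim is proved. Moreover $\int\Theta^p\le C_p\,d^Ne^{-pd}$ for $p\ge1$, so that $\int\Theta^{1+\alpha}+\int\Theta^{1+\alpha/2}\le CI^{1+\theta}$. This yields~\eqref{Rnorm}.

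By the second line of~\eqref{point} and an integration by parts,
$$\int R\,\nabla\varphi_i=-\sum_{j\neq i}\int h(\phi_i(y))\,\nabla\phi_j(y+x_i-x_j)\,dy+O(I^{1+\theta}).$$
Let $r=r_{ij}$ and $n=(x_i-x_j)/r$. For $|y|\le\sqrt r$, \eqref{tail} gives
$$\nabla\phi_j(y+rn)=-A_j\,q(r)\,e^{-y\cdot n}\Big(n+O\Big(\frac{1+|y|^2}{r}\Big)\Big).$$
For $|y|\ge\sqrt r$, the integrand is $O(e^{-r-\alpha|y|})$. By~\eqref{Bi}, the integral equals $-b_{ij}q(r)(n+O(1/r))$. As $q'(r)=-q(r)(1+O(1/r))$, this is the second formula in~\eqref{force}. The same splitting gives $\int\varphi_i^{1+\alpha}\varphi_j\le Cq(r)$, whence the first one.
\end{proof}

\subsection{Coordinates near a sum of ground states}

For each $i$, choose $J_i$ orthonormal eigenfunctions for the negative eigenvalues of $-\Delta-f'(\phi_i)$, making the same choice for equal ground states. They decay faster than $\phi_i$, so that they and their gradients are bounded by $C\phi_i$. After a shift by $x_i$, we obtain $J$ functions $\psi_\nu$, with eigenvalues $-\lambda_\nu$. Let $\lambda=\min_\nu\lambda_\nu>0$.

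The $NK+J$ functions $m_i^{-1/2}\partial_k\varphi_i$ and $\psi_\nu$ will be called the {\it modes}. Their Gram matrix tends to the identity as $d(X)\to+\infty$. Let $P_X$ be the orthogonal projection on their span. It is a Lipschitz function of $X$ in the operator norm. Finally, let $L_X=-\Delta-f'(U_X)$.

\begin{lemma}\label{lem2}
There is $\gamma>0$ such that, if $d(X)$ is large enough and $v\in H^2(\R^N)$, then
$$\langle L_Xv,v\rangle\ge\gamma\|v\|^2-C\|P_Xv\|^2,\qquad\langle L_XP_Xv,P_Xv\rangle\le o(1)\|P_Xv\|^2,$$
and $\|L_XP_Xv\|\le C\|P_Xv\|$. Here $o(1)\to0$ as $d(X)\to+\infty$.
\end{lemma}

\begin{proof}
By~\eqref{Rnorm}, each mode is an eigenfunction of $L_X$ with a nonpositive eigenvalue, up to an error $o(1)$ in $L^2$. This gives the last two inequalities.

The essential spectrum of $-\Delta-f'(\varphi_i)$ is $[1,+\infty)$. By nondegeneracy, there is $\gamma\in(0,1/2)$ such that its quadratic form is at least $2\gamma\|v\|^2-C\sum\langle v,Y\rangle^2$, where the sum runs over the modes $Y$ attached to $\varphi_i$. This settles the case $K=1$. For $K\ge2$, take cut-off functions with $\chi_0^2+\dots+\chi_K^2=1$ and $|\nabla\chi_i|\le C/d$, where $\chi_i=1$ in $B(x_i,d/4)$ and $\chi_i=0$ outside $B(x_i,d/2)$ for $i\ge1$. Then
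$$\langle L_Xv,v\rangle=\sum_{i=0}^K\langle L_X(\chi_iv),\chi_iv\rangle+o(1)\|v\|^2.$$
We have $f'(U_X)=-1+o(1)$ on the support of $\chi_0$, and $f'(U_X)=f'(\varphi_i)+o(1)$ on that of $\chi_i$. Furthermore $\langle\chi_iv,Y\rangle=\langle v,Y\rangle+o(1)\|v\|$ for the modes $Y$ attached to $\varphi_i$. The first inequality follows by summation.
\end{proof}

We shall use two elementary facts, valid when $d(X_0)$ and $d(X_1)$ are large. First, if $\|U_{X_1}-U_{X_0}\|$ is small, then, after permuting $X_1$ by an element of $\SP$,
\be\label{match}
|X_1-X_0|\le C\|U_{X_1}-U_{X_0}\|.
\ee
Indeed, passing to the limit around each center shows that $|X_1-X_0|$ is small after such a permutation, and~\eqref{match} then follows from Taylor's formula.

Second, if $\|v-U_{X_0}\|$ is small, there is a unique $X$ near $X_0$ such that
\be\label{orth}
w=v-U_X\ \hbox{ is orthogonal to all the functions }\partial_k\varphi_i.
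\ee
Moreover $|X-X_0|\le C\|v-U_{X_0}\|$, and $v\mapsto X$ is $C^1$ with a derivative bounded by $C$. This is the implicit function theorem, the Jacobian matrix being close to the diagonal matrix of the $m_i$. We then put
$$a_\nu=\langle w,\psi_\nu\rangle,\qquad W=\|w\|^2,\qquad\Lambda(X,a)=|a|^2+I(X)^{1/2},$$
and we call $z=(X,a)\in\Conf_K\times\R^J$ the {\it coordinates} of $v$. By~\eqref{match}, they are unique up to the action of $\SP$.

\subsection{The motion of the coordinates}

A bounded solution which is in $L^2$ at some time is afterwards continuous in $H^2$ and $C^1$ in $L^2$. Let $\delta_0>0$ be small. We say that a solution $u$ is {\it admissible} in a time interval if $0<u\le M$ and $|\nabla u|\le M$ there, and if $u(t,\cdot)$ has coordinates $(X(t),a(t))$, continuous in $t$, with $W+I\le\delta_0$. The coordinates are then $C^1$. By the gradient bound,
\be\label{interp}
\|w\|_{L^\infty}\le C\|w\|^{2/(N+2)}.
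\ee

\begin{lemma}\label{lem3}
If $\delta_0$ is small enough, every admissible solution satisfies
\begin{align}
\dot X&=\nabla I(X)+O(I/d+W),\label{dX}\\
\dot a_\nu&=\lambda_\nu a_\nu+O(I+W),\label{da}\\
\dot W&\le-\gamma W+C\big(|a|^2+I^{1+\theta}\big).\label{dW}
\end{align}
\end{lemma}

\begin{proof}
The function $w=u-U_X$ solves
$$w_t=\sum_i\dot x_i\cdot\nabla\varphi_i-L_Xw+R+G,\qquad G=f(U_X+w)-f(U_X)-f'(U_X)w.$$
By~\eqref{h}, $|G|\le C|w|^{1+\alpha}$ and $|G|\,U_X\le Cw^2$. Let $Y$ be a mode with eigenvalue $-\mu$. Since $|Y|\le C\varphi_i$ for some $i$, we have $\langle G,Y\rangle=O(W)$. By~\eqref{Rnorm}, we also have $-\langle L_Xw,Y\rangle=\mu\langle w,Y\rangle+O(W+I^{1+\theta})$. The scalar product of two distinct modes is $O(I^{1/2})$. Differentiating the orthogonality conditions therefore gives
$$m_i\dot x_i=-\int R\,\nabla\varphi_i+O\big(W+I^{1+\theta}+(\|w\|+I^{1/2})|\dot X|\big).$$
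With~\eqref{force}, we get first $|\dot X|\le C(I+W)$ and then~\eqref{dX}. Differentiating $a_\nu$ gives~\eqref{da} in the same way. Lastly,
$$\tfrac12\dot W=-\langle L_Xw,w\rangle+\langle R+G,w\rangle.$$
Since $\|P_Xw\|\le C|a|$, \eqref{dW} follows from Lemma~\ref{lem2}, \eqref{Rnorm} and~\eqref{interp}.
\end{proof}

In view of~\eqref{gradI}, these estimates imply
\be\label{dI}
\begin{gathered}
\dot I\ge cI^2-CIW,\qquad|\dot I|\le CI(I+W),\\
\frac{d}{dt}|a|^2\ge\lambda|a|^2-C(I^2+W^2).
\end{gathered}
\ee

\begin{lemma}\label{lem4}
There is $C_0\ge2$ such that, for $\delta_0$ small enough, the following holds for every admissible solution.
\begin{enumerate}
\item[(i)] $W+I\le C\|u_t\|$.
\item[(ii)] If the time interval is unbounded from below, or if the inequality
\be\label{slave}
W\le C_0\big(|a|^2+I^{1+\theta}\big)
\ee
holds at its initial time, then~\eqref{slave} holds throughout, and $\dot\Lambda\ge c\Lambda^3$.
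\item[(iii)] If the interval is $(-\infty,0]$, then $|a(t)|^2\le CI^2+|a(0)|^2e^{\lambda t/2}$. If in addition $K\ge2$, then
\be\label{reduced}
|\dot X-\nabla I(X)|\le CI/d
\ee
for all $t$ negative enough, and for all $t\le0$ when $|a(0)|\le I(X(0))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\ep=\|u_t\|$. We may assume $\ep\le1$. The coordinates are Lipschitz functions of $u(t,\cdot)$, so $|\dot X|+|\dot a|+|\dot W|\le C\ep$. From~\eqref{dX} and~\eqref{gradI} we get $I\le C(\ep+W)$. From~\eqref{da} we then get $|a|\le C(\ep+W)$. Now~\eqref{dW} gives $W\le C(\ep+W^{1+\theta})$. Since $W$ is small, (i) follows.

(ii) Let $D=W-C_0(|a|^2+I^{1+\theta})$, and let $C'$ be the constant in~\eqref{dW}. Choose $C_0\ge4C'/\gamma$. By~\eqref{dW} and~\eqref{dI}, for $\delta_0$ small,
$$\dot D\le-\frac\gamma2W+2C'\big(|a|^2+I^{1+\theta}\big)\le-\frac\gamma2D.$$
As $D$ is bounded, $D\le0$ in both cases. Inserting~\eqref{slave} into~\eqref{dI}, we obtain
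\be\label{dI2}
\frac{d}{dt}|a|^2\ge\frac\lambda2|a|^2-CI^2,\qquad\dot I\ge cI^2-CI|a|^2.
\ee
Hence $\dot\Lambda\ge c(|a|^2+I^{3/2})\ge c\Lambda^3$.

(iii) Let $B=|a|^2-C_1I^2$. For $C_1\ge1$ large and then $\delta_0$ small, \eqref{dI} and~\eqref{dI2} give $\dot B\ge\lambda B/2$. So $B(t)\le B(0)e^{\lambda t/2}$ for $t\le0$, which is the first assertion. Let now $K\ge2$. If $|a(0)|\le I(X(0))$, then $B\le0$ for all $t\le0$. In general, $|\dot I|\le C\delta_0I$ shows that $I(X(t))^2\ge I(X(0))^2e^{\lambda t/4}$, so that $|a|^2\le(C_1+1)I^2$ for $t$ negative enough. Whenever $|a|\le CI$, \eqref{slave} gives $W\le CI^{1+\theta}\le CI/d$, and~\eqref{reduced} follows from~\eqref{dX}.
\end{proof}

\section{Proof of Theorem~\ref{th1}}\label{sec4}

We first obtain the splitting~\eqref{resol}, and then study the curve of the centers.

\subsection{The splitting into ground states}\label{sec41}

After a shift in time, $T(u)>0$. Let $M$ be a bound for $u$ and $|\nabla u|$ in $(-\infty,0]\times\R^N$. Take $t_n\to-\infty$ such that $v_n=u(t_n,\cdot)$ is bounded in $L^2$.

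\medskip
\noindent{\it Step 1: the solution is almost stationary in the past.} By parabolic smoothing, $u(t_n+1,\cdot)$ is bounded in $H^1$, so its energy is bounded. Since $\frac{d}{dt}E[u]=-\|u_t\|^2$, we get $\int_{-\infty}^0\|u_t\|^2dt<+\infty$. The function $u_t$ solves a linear equation with a bounded potential. Hence $\|u_t(t,\cdot)\|\le C\|u_t(s,\cdot)\|$ for $t-1\le s\le t$, and
\be\label{ut}
\|u_t(t,\cdot)\|\to0\ \hbox{ as }t\to-\infty.
\ee

\noindent{\it Step 2: splitting along a sequence.} Let $\eta$ be as in~\eqref{eta}. The set $\{v_n\ge\eta\}$ is nonempty for large $n$. Otherwise we would have $u\le\eta e^{-(t-t_n)/2}$ for $t\ge t_n$ along a subsequence, and $u$ would vanish. By the gradient bound and the $L^2$ bound, this set is covered by a bounded number of unit balls centered in it.

We extract a subsequence and group the balls that remain at bounded distance from one another. This gives $K\ge1$ sequences $x_i^n$, whose mutual distances tend to infinity, such that $\{v_n\ge\eta\}$ stays at bounded distance from $\{x_1^n,\dots,x_K^n\}$ and $v_n(\cdot+x_i^n)$ converges locally uniformly to a nonzero limit. By~\eqref{ut}, this limit is a nonnegative steady state. It is Lipschitz and belongs to $L^2$. After a bounded change of $x_i^n$, it is therefore a ground state $\phi_i$.

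Let $X_n=(x_1^n,\dots,x_K^n)$ and $w_n=v_n-U_{X_n}$. By~\eqref{ut} and~\eqref{Rnorm},
$$-\Delta w_n+V_nw_n\to0\ \hbox{ in }L^2,\qquad V_n=-\int_0^1f'(U_{X_n}+sw_n)\,ds.$$
The potentials $V_n$ are bounded, and $V_n\ge1/2$ outside $K$ balls of a fixed radius centered at the points $x_i^n$. In these balls, $w_n\to0$ uniformly. Multiplying by $w_n$, we conclude that $\|w_n\|\to0$.

\medskip
\noindent{\it Step 3: splitting for all early times.} We apply Section~\ref{sec3} to $\Phi=(\phi_1,\dots,\phi_K)$. With the constant of Lemma~\ref{lem4}(i), choose $t_*$ such that $C\|u_t\|\le\delta_0/2$ for all $t\le t_*$. For large $n$, we have $t_n<t_*$ and $v_n$ has coordinates with $W+I<\delta_0$. These coordinates can be continued in both time directions as long as $W+I\le\delta_0$. By Lemma~\ref{lem4}(i), this threshold is never reached in $(-\infty,t_*]$. Thus $u$ is admissible there, and $W+I\to0$ as $t\to-\infty$.

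By~\eqref{interp}, $w\to0$ in $L^\infty$. Since $\Delta u=u_t-f(u)$ is bounded in $L^2$, we also have $w\to0$ in $H^1$. This proves~\eqref{resol} and the convergence of the energy.

If $K=1$, then Lemma~\ref{lem4}(ii)--(iii) shows that $W$ decays exponentially as $t\to-\infty$. So does $\dot X$ by~\eqref{dX}, and we are in case~(i).

\subsection{The behavior of the centers as $t\to-\infty$}\label{sec42}

Let $K\ge2$. Choose $t_1$ very negative, so that~\eqref{reduced} holds for $t\le t_1$, and use the backward time $\tau=t_1-t+1/I(X(t_1))$. Then~\eqref{sep} and~\eqref{shape} follow from the next lemma, which completes the proof of Theorem~\ref{th1}.

\begin{lemma}\label{lem5}
Let $X:[\tau_0,+\infty)\to\Conf_K$ be a $C^1$ curve such that
$$\Big|\frac{dX}{d\tau}+\nabla I(X)\Big|\le C\,\frac Id,\qquad\tau_0\,I(X(\tau_0))=1.$$
If $\tau_0$ is larger than a number that does not depend on the curve, then $d(X)=\ln\tau-\frac{N-1}{2}\ln\ln\tau+O(1)$, and $X/\ln\tau$ converges as $\tau\to+\infty$ to a balanced packing $\xi$. Furthermore,
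\be\label{upper}
|\xi|^2\le\frac{|X(\tau_0)|^2}{(\ln\tau_0)^2}+\frac{4}{(\ln\tau_0)^{1/2}}.
\ee
\end{lemma}

The proof uses Kurdyka's inequality~\cite[Theorem~1]{Ku} in the field of real numbers with the exponential function, which is o-minimal by~\cite{W}. It reads as follows. {\it Let $\Omega\subset\R^n$ be a bounded open set and $H:\Omega\to(0,+\infty)$ a $C^1$ function, both definable in this structure. Then there are $\rho>0$ and an increasing $C^1$ function $\Psi:(0,\rho)\to(0,+\infty)$ such that $\Psi'(H)\,|\nabla H|\ge1$ wherever $H<\rho$.}

\begin{proof}
{\it Step 1: the distance between the centers.} As long as $d$ is large, \eqref{gradI} gives $-CI^2\le dI/d\tau\le-cI^2$. So $I$ decreases, $d$ remains large, and
\be\label{tauI}
c\le\tau\,I(X(\tau))\le C\ \hbox{ for all }\tau\ge\tau_0.
\ee
Since $I$ is comparable to $q(d)$, the expansion of $d$ follows.

\medskip
\noindent{\it Step 2: a Lyapunov function.} Put $s=\ln\tau$, $\sigma=\ln s$ and $Z=X/s$. By Step~1,
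\be\label{Xs}
\frac{dX}{ds}=-e^s\,\nabla I(X)+O(1/s).
\ee
Consequently
$$\frac{dZ}{d\sigma}=-\nabla_Z\mathcal G(Z,s)+O(1/s),\qquad\hbox{where }\ \mathcal G(Z,s)=\frac{|Z|^2}{2}+\frac{e^s}{s}\,I(sZ).$$
Using $rq'(r)=-(r+\frac{N-1}{2})q(r)$, we compute
$$s\,\partial_s\mathcal G=\frac1s\sum_{i<j}b_{ij}\,e^sq(r_{ij})\Big(s-r_{ij}-\frac{N+1}{2}\Big).$$
Along the curve, $e^sq(r_{ij})\le C$ and $r_{ij}\ge s-C\ln s$. If $r_{ij}\ge s$, then $e^sq(r_{ij})(r_{ij}-s)\le1$. Therefore $s\,\partial_s\mathcal G=O(s^{-1}\ln s)$ along the curve.

We now introduce the variable $\zeta=s^{-1/4}$, for which $d\zeta/d\sigma=-\zeta/4$, and the function
$$H(Z,\zeta)=\mathcal G(Z,\zeta^{-4})+\zeta^2.$$
Along the curve, $\partial_\zeta H=2\zeta+O(\zeta^3\ln s)$. For $\tau_0$ large, it follows that
\begin{align*}
\frac{dH}{d\sigma}&=-|\nabla_ZH|^2+O\big(\zeta^4|\nabla_ZH|\big)-\frac{\zeta^2}{2}+O(\zeta^4\ln s)\\
&\le-\frac14\big(|\nabla_ZH|^2+\zeta^2\big).
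\end{align*}
Both the full gradient $\nabla H$ and the velocity of $(Z,\zeta)$ are $O(|\nabla_ZH|+\zeta)$. Hence
\be\label{angle}
-\frac{dH}{d\sigma}\ge c\,|\nabla H|\,\Big|\frac{d(Z,\zeta)}{d\sigma}\Big|.
\ee

\noindent{\it Step 3: convergence.} Along the curve, $H$ decreases strictly to a limit $H_\infty\ge0$. In particular $|Z|$ is less than some constant $A$. The function $H-H_\infty$ is smooth, positive and definable in the bounded open definable set
$$\Omega=\big\{(Z,\zeta):\ Z\in\Conf_K,\ |Z|<A,\ 0<\zeta<1,\ H(Z,\zeta)>H_\infty\big\},$$
which contains the curve. By Kurdyka's inequality and~\eqref{angle}, for large $\sigma$,
$$c\,\Big|\frac{dZ}{d\sigma}\Big|\le-\frac{d}{d\sigma}\Psi(H-H_\infty).$$
As $\Psi>0$, the curve $Z$ has finite length, and it converges to some $\xi$. By~\eqref{tauI}, $H_\infty=|\xi|^2/2$. This is less than the initial value of $H$, which gives~\eqref{upper}.

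\medskip
\noindent{\it Step 4: the limit is balanced.} By Step~1, $\min_{i\neq j}|\xi_i-\xi_j|=1$. By~\eqref{Xs},
$$m_i\frac{dx_i}{ds}=\sum_{j\neq i}\omega_{ij}(s)\,\frac{x_i-x_j}{r_{ij}}+O(1/s),\qquad\omega_{ij}(s)=-b_{ij}\,e^sq'(r_{ij})>0.$$
The functions $\omega_{ij}$ are bounded, and they tend to $0$ unless $(i,j)$ is a contact of $\xi$. At a contact, $(x_i-x_j)/r_{ij}\to\xi_i-\xi_j$. We average this identity over $[\ln\tau_0,s]$ and let $s\to+\infty$ along a sequence for which the averages of the $\omega_{ij}$ converge. The result is~\eqref{bal}.
\end{proof}

\section{Proof of Theorems~\ref{th2} and~\ref{th3}}\label{sec5}

Let $\Phi$ be a list of $K\ge1$ nondegenerate ground states, and let $M_1=1+\max_i\|\phi_i\|_{L^\infty}$. The Duhamel formula for $u_t-\Delta u+u=h(u)$ provides a number $M\ge M_1$ with the following property. If $u$ is ancient, or if its initial gradient is bounded by $1+\sum_i\|\nabla\phi_i\|_{L^\infty}$, then $|\nabla u|\le M$ as long as $u\le M_1$. We use Section~\ref{sec3} with this $M$, which depends only on $N$, $f$ and $\Phi$. For $\delta>0$ small, we set
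$$\cD=\{z=(X,a):\Lambda(z)<2\delta\},\qquad\Sigma=\{z:\Lambda(z)=\delta\}.$$

\subsection{Solutions with prescribed coordinates}

\begin{proposition}\label{prop}
If $\delta$ is small enough, then for each $z\in\cD$ there is a unique ancient solution $u_z$ which is admissible in $(-\infty,0]$ and has coordinates $z$ at time $0$. It is of type $\Phi$. The map $z\mapsto u_z$ is continuous, and the coordinates of $u_z(t,\cdot)$ are continuous in $(t,z)\in(-\infty,0]\times\cD$.
\end{proposition}

\begin{proof}
{\it Step 1: continuation.} For $z=(X,a)$ with $\Lambda(z)\le2\delta$, let $v_z=U_X+w_z$, where $w_z$ is the unique linear combination of the modes such that $v_z$ has coordinates $z$. Then $\|w_z\|^2\le2|a|^2$ and $|w_z|+|\nabla w_z|\le C|a|\,U_X$. In particular, $v_z>0$ and~\eqref{slave} holds for $v_z$.

We claim that the solution starting from $v_z$ remains admissible as long as $\Lambda\le3\delta$. Indeed, while it is admissible with $\Lambda\le3\delta$, Lemma~\ref{lem4}(ii) gives
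\be\label{small}
W+I\le C\delta<\delta_0/2,
\ee
and~\eqref{interp} then gives $u\le M_1-1/2$. So none of the conditions defining admissibility can be lost. The same argument applies to any solution of type $\Phi$, starting from $t=-\infty$.

\medskip
\noindent{\it Step 2: existence.} Let $S>0$. Given $z'$ with $\Lambda(z')\le2\delta$, we run the solution starting from $v_{z'}$ until time $S$, or until $\Lambda=2\delta$ if this happens earlier. Let $\mathcal F(z')$ be its coordinates at the stopping time. Since $\dot\Lambda\ge c\Lambda^3$, the level $2\delta$ is crossed transversally. Hence the stopping time and $\mathcal F$ are continuous.

We have $\mathcal F(z')=z'$ when $\Lambda(z')=2\delta$. So $\mathcal F$ extends by the identity to a continuous map of $\R^{NK+J}$ into itself. Moreover $|\mathcal F(z')-z'|\le CS$, by~\eqref{dX} and~\eqref{da}. By Brouwer's theorem, $\mathcal F$ is onto. A preimage of $z\in\cD$ must lie in $\cD$ and have stopping time $S$. After a shift in time, we get a solution which is admissible in $[-S,0]$ and has coordinates $z$ at time $0$.

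Let $S\to+\infty$. Along a subsequence, these solutions and their coordinates converge locally uniformly. The bound~\eqref{small} and the orthogonality conditions pass to the limit, and the limit solution is positive by the strong maximum principle. We thus obtain a solution $u_z$, admissible in $(-\infty,0]$. By Lemma~\ref{lem4}(ii), $\Lambda\to0$ and $W\to0$ as $t\to-\infty$. Hence $u_z$ satisfies~\eqref{mass}, and it is of type $\Phi$ as in Section~\ref{sec41}.

\medskip
\noindent{\it Step 3: a cone condition.} Let $u$ and $\widetilde u$ be admissible in $(-\infty,0]$, with coordinates in $\cD$ at time $0$. Since $\Lambda$ is nondecreasing, both satisfy~\eqref{small} for all $t\le0$. Put $v=\widetilde u-u$, $P=P_{X(t)}$ and $Q=1-P$, where $X(t)$ refers to $u$. We claim that, for $\rho>0$ small and then $\delta$ small,
\be\label{cone}
\|Qv\|\le\|Pv\|\ \hbox{ at every time at which }\|v\|<\rho.
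\ee

We have $v_t=-L_Xv+Vv$, with $|V|\le C(|w|+|v|)^\alpha$. When $\|v\|\le\rho$, interpolation as in~\eqref{interp} makes $\|V\|_{L^\infty}$ as small as we wish. The operator norm of $\dot P$ is small too, by~\eqref{dX}. Let $\Gamma=\|Qv\|^2-\|Pv\|^2$. As $L_X$ is symmetric, the cross terms cancel, and Lemma~\ref{lem2} gives
\begin{align*}
\dot\Gamma&=-2\langle L_XQv,Qv\rangle+2\langle L_XPv,Pv\rangle+2\langle Vv,(Q-P)v\rangle-2\langle\dot Pv,v\rangle\\
&\le-2\gamma\|Qv\|^2+\frac\gamma2\|v\|^2.
\end{align*}
Therefore $\dot\Gamma\le-\gamma\Gamma$ whenever $\Gamma\ge0$ and $\|v\|\le\rho$.

If~\eqref{cone} failed at some time, $\Gamma$ would then grow exponentially backward in time as long as $\|v\|\le\rho$. So there would be an earlier time at which $\|v\|=\rho$ and $\Gamma>0$. At that time, $v=U_{\widetilde X}-U_X+O(\sqrt\delta)$ in $L^2$. By~\eqref{match}, $|\widetilde X-X|\le C\rho$ after a permutation. By Taylor's formula, $U_{\widetilde X}-U_X$ is a combination of modes up to $O(\rho^2)$. Thus $\|Qv\|\le C(\rho^2+\sqrt\delta)<\rho/2$, which contradicts $\Gamma>0$. This proves~\eqref{cone}.

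\medskip
\noindent{\it Step 4: uniqueness and continuity.} Let $z$ and $\widetilde z$ be the coordinates of $u$ and $\widetilde u$ at time $0$, and assume that they are close. Then $\|v(0)\|<\rho$. Taking the scalar products of $v(0)$ with the modes, we find $\|Pv(0)\|\le C|\widetilde z-z|$. While $\|v\|<\rho$, Lemma~\ref{lem2} and~\eqref{cone} give
$$\Big|\frac{d}{dt}\|Pv\|^2\Big|\le C\|v\|^2\le2C\|Pv\|^2.$$
Hence $\|v(t)\|\le Ce^{C|t|}|\widetilde z-z|$ for all $t\le0$ such that the right-hand side is less than $\rho$. This proves the uniqueness. It also proves that $u_z$ depends continuously on $z$ in $L^2$, and so in $L^\infty$, locally uniformly in $t\le0$. The remaining assertions follow from parabolic smoothing and from the continuous dependence in the Cauchy problem.
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}\label{sec52}

Let $u$ be a solution of type $\Phi$. It is admissible for early times, and $\Lambda\to0$ as $t\to-\infty$. If $K\ge2$, then $\Lambda>0$. If $K=1$ and $u$ is not stationary, then $\Lambda$ is not identically zero, by~\eqref{slave}. Step~1 above and the inequality $\dot\Lambda\ge c\Lambda^3$ show that in both cases $\Lambda$ reaches the value $\delta$ at a first time $t^*=t^*(u)$, and that $u$ is admissible until then. By Proposition~\ref{prop},
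\be\label{param}
u=u_z(\cdot-t^*,\cdot)\ \hbox{ for some }z\in\Sigma.
\ee
The time $t^*$ is determined by $u$, and so is $z$ up to the action of $\SP$. Conversely, all the solutions~\eqref{param} are of type $\Phi$. For $K\ge2$, we have thus obtained a continuous bijection from $\R\times(\Sigma/\SP)$ onto $\cA_\Phi$.

Let us show that its inverse is continuous. For any $u\in\cA_\Phi$, the quantity $\Lambda$ needs a time at least $c\delta$ to go from $\delta/2$ to $\delta$, since $|\dot\Lambda|\le C$. During that time, $\|u_t\|\ge c(W+I)\ge c\delta^2$ by Lemma~\ref{lem4}(i). So there is $\ep_0>0$, independent of $u$, such that
\be\label{drop}
E[u(t,\cdot)]\le\sum_iE[\phi_i]-\ep_0\ \hbox{ for all }t\ge t^*(u).
\ee
Now let $u_n\to u$ in $\cA_\Phi$. Choose $t_0$ such that $E[u(t_0,\cdot)]>\sum_iE[\phi_i]-\ep_0$. The same inequality holds for $u_n$ with $n$ large, so $t_0<t^*(u_n)$ by~\eqref{drop}. Up to permutations, the coordinates of $u_n$ converge to those of $u$ at time $t_0$, and then uniformly on an interval $[t_0,t^*(u)+\ep]$. As the level $\Lambda=\delta$ is crossed transversally, the crossing times and the crossing points converge.

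Finally, for each $(X,a)\in\Conf_K\times\R^J$, the function $s\mapsto\Lambda(e^sX,e^{-s}a)$ is strictly decreasing. It tends to $0$ as $s\to+\infty$. For very negative $s$ it exceeds $\delta$, provided $\delta^2<\min b_{ij}$. Therefore $(s,X,a)\mapsto(e^sX,e^{-s}a)$ is a homeomorphism from $\R\times\Sigma$ onto $\Conf_K\times\R^J$. It commutes with $\SP$, and Theorem~\ref{th2} follows.\hfill$\Box$

\subsection{Proof of Theorem~\ref{th3}}

We use the solutions $u_z$ with $z=(X,a)\in\cD$ and $|a|\le I(X)$. By Lemma~\ref{lem4}(iii), their centers satisfy, in the time $\tau=-t$,
\be\label{back}
\frac{dX}{d\tau}=-\nabla I(X)+O(I/d)\ \hbox{ for all }\tau\ge0,
\ee
with a uniform constant. For a pair $e=(i,j)$, we write $b_e=b_{ij}$ and $r_e(X)=|x_i-x_j|$.

\medskip
\noindent{\it Proof of (i).} Let $\xi$ be strictly balanced, let $\mathcal C$ be its set of contacts, and let $\ell_e=\nabla r_e(\xi)$. Condition~\eqref{bal} means that $\xi=\sum_{e\in\mathcal C}\omega_e\ell_e$, here with all $\omega_e>0$. Let $\mathcal H$ be the span of the vectors $\ell_e$, $e\in\mathcal C$, and let $\Pi$ be the orthogonal projection on $\mathcal H^\perp$. On $\mathcal H$, the function
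$$\mathcal V(p)=(\xi,p)+\sum_{e\in\mathcal C}b_e\,e^{-(\ell_e,p)}=\sum_{e\in\mathcal C}\big(\omega_e(\ell_e,p)+b_e\,e^{-(\ell_e,p)}\big)$$
is coercive and has a positive definite Hessian. Let $p_*$ be its minimum point. Consider the symmetric operator on $\mathcal H^\perp$ given by
$$\mathcal B=\Pi\sum_{e\in\mathcal C}b_e\,e^{-(\ell_e,p_*)}\,D^2r_e(\xi).$$
Choose $\beta\in(0,1/2)$ which is not an eigenvalue of $\mathcal B$. For $y\in\mathcal H^\perp$, let $y_+$ and $y_-$ be the components of $y$ along the eigenvalues larger and smaller than $\beta$, respectively.

Let $\varrho(\tau)$ solve $\dot\varrho=q(\varrho)$ with $\varrho(0)=\varrho_0$ large. Then $\varrho\sim\ln\tau$ as $\tau\to+\infty$. We take $\varrho$ as the new time and write
$$X=\varrho\,\xi+p+\varrho^\beta y,\qquad p\in\mathcal H,\ \ y\in\mathcal H^\perp.$$
For a small $\ep>0$, we consider the block
\be\label{block}
|p-p_*|\le\ep,\qquad|y_-|\le1,\qquad|y_+|\le1.
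\ee
In this block, the pairs $e\notin\mathcal C$ contribute to $\nabla I/q(\varrho)$ a term which is exponentially small in $\varrho$. For $e\in\mathcal C$, since $r_e$ is homogeneous of degree one and $(\ell_e,y)=0$,
$$r_e(X)=\varrho+(\ell_e,p)+O(\varrho^{2\beta-1}),\quad\nabla r_e(X)=\ell_e+\varrho^{\beta-1}D^2r_e(\xi)\,y+O(1/\varrho).$$
Thus~\eqref{back} becomes
$$\frac{dX}{d\varrho}=\sum_{e\in\mathcal C}\big(b_e\,e^{-(\ell_e,p)}+o(1)\big)\big(\ell_e+\varrho^{\beta-1}D^2r_e(\xi)\,y\big)+O(1/\varrho).$$
Here the terms $o(1)$ are scalars, which tend to $0$ uniformly as $\varrho_0\to+\infty$. We project on $\mathcal H$ and on $\mathcal H^\perp$, using $\Pi\ell_e=0$, and get
$$\frac{dp}{d\varrho}=-\nabla\mathcal V(p)+o(1),\qquad\varrho\,\frac{dy}{d\varrho}=(\mathcal B-\beta)\,y+O(\ep)+o(1).$$

We fix $\ep$ small and then $\varrho_0$ large. In the block, $|p-p_*|$ is then strictly decreasing when it equals $\ep$, and $|y_-|$ is strictly decreasing when it equals $1$. On the contrary, $|y_+|$ is strictly increasing when it equals $1$.

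Consider the solutions $u_z$ with $a=0$, $p=p_*$, $y_-=0$ and $|y_+|\le1$ at $\tau=0$. They can leave the block only through the face $|y_+|=1$, and they do so transversally. Suppose that all of them leave it. By the continuity in Proposition~\ref{prop}, the value of $y_+$ at the exit time then defines a continuous retraction of a closed ball onto its boundary, which is impossible. (If the ball is reduced to a point, no exit can occur.) So one of these solutions satisfies~\eqref{block} for all $\tau\ge0$, and its shape is $\xi$.

\medskip
\noindent{\it Proof of (ii).} We first observe that $|\xi|^2$ takes finitely many values on the balanced packings. Those with a given contact set form a semialgebraic set. It has finitely many components, each of which is connected by piecewise $C^1$ arcs. Along such an arc, $(\xi,\xi')=\sum_e\omega_e\,(r_e(\xi))'=0$.

Let $\xi^*$ minimize $|\xi|^2$ among all packings. Then $d(\xi^*)=1$. By the above observation, there is $\ep>0$ such that every balanced packing with $|\xi|^2<|\xi^*|^2+\ep$ is a minimizer. For large $r$, consider the open subset of $\cD$ defined by
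$$|X-r\xi^*|<1,\qquad|a|<I(X).$$
For $z=(X,a)$ in this set, put $\tau_0=1/I(X)$, so that $\ln\tau_0=r+O(\ln r)$. By~\eqref{back}, Lemma~\ref{lem5} applies to the centers of $u_z$ in the time $\tau_0-t$. By~\eqref{upper}, the shape $\xi$ of $u_z$ satisfies $|\xi|^2\le|\xi^*|^2+o(1)$ as $r\to+\infty$, uniformly in $z$. So it is a minimizer for large $r$. The map $z\mapsto u_z$ is continuous and locally injective between manifolds of the same dimension. By invariance of domain, these solutions fill an open subset of $\cA_\Phi$.\hfill$\Box$

\section{Proof of Corollaries~\ref{cor1}, \ref{cor2} and~\ref{cor3}}\label{sec6}

\begin{proof}[Proof of Corollary~$\ref{cor1}$]
For $N=1$, the first integral $\phi'^2/2+F(\phi)=0$ shows that there is at most one ground state. It is nondegenerate, because the linearized equation cannot have two independent decaying solutions. Its Morse index is $1$, because $\phi'$ has exactly one zero. So Theorems~\ref{th1} and~\ref{th2} apply. Ordering the points identifies the quotient in Theorem~\ref{th2} with $\{x_1<\dots<x_K\}\times\R^K$, which is homeomorphic to $\R^{2K}$.

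Let $\xi_1<\dots<\xi_K$ be balanced. Only consecutive points can be in contact. Summing~\eqref{bal} gives $\sum_j\xi_j=0$ and $\omega_{i,i+1}=-m_1\sum_{j\le i}\xi_j>0$ for $i<K$. Hence all consecutive points are in contact, and $\xi_i=i-(K+1)/2$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor2}$]
For the functions~\eqref{models}, a ground state exists, and it is unique and nondegenerate. For $N\ge2$, this is proved in~\cite{Kw} for the power and in~\cite{LR} for the cubic function, which is a double-power nonlinearity up to scaling. By uniqueness, the ground state is the solution obtained in~\cite{BGK,BL} by minimization under one constraint. So its Morse index is $1$, and $J=K$.

The assertions for $K\ge2$ follow from Theorems~\ref{th1} and~\ref{th2}, since the space of unordered configurations is connected. For $K=1$, we have $\Sigma=\R^N\times\{\pm\sqrt\delta\}$. By~\eqref{param} and the uniqueness in Proposition~\ref{prop}, there are exactly two nonstationary solutions up to shifts.
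\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor3}$]
The weights are equal, and we may take them equal to $1$. A balanced packing satisfies $\sum_i\xi_i=0$ and has at least one positive stress. This settles the case $K=2$, in which the packing is strictly balanced.

Let $K=3$. If all three stresses are positive, the triangle is equilateral. Assume now that $\omega_{13}=0$. If also $\omega_{12}=0$, then $\xi_1=0$ and $|\xi_2|=|\xi_3|=1/2$, which is not a packing. So $\omega_{12}>0$, and likewise $\omega_{23}>0$. By~\eqref{bal}, the origin lies on both lines $(\xi_1\xi_2)$ and $(\xi_2\xi_3)$. Either these lines coincide, or $\xi_2=0$ and $\xi_1=-\xi_3$. In both cases the packing is a chain. Chains and triangles are strictly balanced, with stresses $1$ and $1/3$ respectively, so Theorem~\ref{th3}(i) applies.

Lastly, let $N=2$ and $\xi_6=0$. Let $\xi_1,\dots,\xi_5$ be unit vectors with zero sum, close to the vertices of a regular pentagon. The only contacts are the pairs $(i,6)$, and~\eqref{bal} holds with $\omega_{i6}=1$. Modulo rotations, these packings form a surface, in which those having a symmetry form finitely many curves. All of them are shapes, by Theorem~\ref{th3}(i).
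\end{proof}

\begin{thebibliography}{99}

\bibitem{BBK} Y. Baryshnikov, P. Bubenik and M. Kahle, {\it Min-type Morse theory for configuration spaces of hard spheres}, Int. Math. Res. Not. (2014).

\bibitem{BLZ} P. W. Bates, K. Lu and C. Zeng, {\it Approximately invariant manifolds and global dynamics of spike states}, Invent. Math. 174 (2008).

\bibitem{BGK} H. Berestycki, T. Gallou\"et and O. Kavian, {\it \'Equations de champs scalaires euclidiens non lin\'eaires dans le plan}, C. R. Acad. Sci. Paris 297 (1983).

\bibitem{BL} H. Berestycki and P.-L. Lions, {\it Nonlinear scalar field equations, I}, Arch. Ration. Mech. Anal. 82 (1983).

\bibitem{BJP} J. Busca, M. A. Jendoubi and P. Pol\'a\v{c}ik, {\it Convergence to equilibrium for semilinear parabolic problems in $\R^N$}, Comm. Partial Differential Equations 27 (2002).

\bibitem{CJ} R. Chill and M. A. Jendoubi, {\it Convergence to steady states in asymptotically autonomous semilinear evolution equations}, Nonlinear Anal. 53 (2003).

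\bibitem{CD} R. C\^ote and H. Du, {\it Construction of multi solitary waves with symmetry for the nonlinear damped Klein-Gordon equation}, preprint.

\bibitem{CMY} R. C\^ote, Y. Martel and X. Yuan, {\it Long-time asymptotics of the one-dimensional damped nonlinear Klein-Gordon equation}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{CMYZ} R. C\^ote, Y. Martel, X. Yuan and L. Zhao, {\it Description and classification of 2-solitary waves for nonlinear damped Klein-Gordon equations}, Comm. Math. Phys. 388 (2021).

\bibitem{dPG} M. del Pino and K. T. Gkikas, {\it Ancient multiple-layer solutions to the Allen-Cahn equation}, Proc. Roy. Soc. Edinburgh Sect. A 148 (2018).

\bibitem{Ei} S.-I. Ei, {\it The motion of weakly interacting pulses in reaction-diffusion systems}, J. Dynam. Differential Equations 14 (2002).

\bibitem{F} E. Feireisl, {\it On the long time behaviour of solutions to nonlinear diffusion equations on $\R^N$}, NoDEA 4 (1997).

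\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, {\it Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. 7A (1981).

\bibitem{GS} R. L. Graham and N. J. A. Sloane, {\it Penny-packing and two-dimensional codes}, Discrete Comput. Geom. 5 (1990).

\bibitem{GWZ} H. Guo, K. Wang and M. Zhou, {\it The Hamel-Nadirashvili conjecture for the Fisher-KPP equation}, arXiv:2610.27896.

\bibitem{GM} J.-S. Guo and Y. Morita, {\it Entire solutions of reaction-diffusion equations and an application to discrete diffusive equations}, Discrete Contin. Dyn. Syst. 12 (2005).

\bibitem{HNa} F. Hamel and N. Nadirashvili, {\it Travelling fronts and entire solutions of the Fisher-KPP equation in $\R^N$}, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{HN} F. Hamel and H. Ninomiya, {\it Localized and expanding entire solutions of reaction-diffusion equations}, arXiv:2005.07420.

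\bibitem{JL} J. Jendrej and A. Lawrie, {\it Dynamics of kink clusters for scalar fields in dimension $1+1$}, preprint.

\bibitem{Ku} K. Kurdyka, {\it On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier 48 (1998).

\bibitem{KMP} K. Kurdyka, T. Mostowski and A. Parusi\'nski, {\it Proof of the gradient conjecture of R.~Thom}, Ann. of Math. 152 (2000).

\bibitem{Kw} M. K. Kwong, {\it Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$}, Arch. Ration. Mech. Anal. 105 (1989).

\bibitem{LR} M. Lewin and S. Rota Nodari, {\it The double-power nonlinear Schr\"odinger equation and its generalizations: uniqueness, non-degeneracy and applications}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{LN} Y. Li and W.-M. Ni, {\it Radial symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Comm. Partial Differential Equations 18 (1993).

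\bibitem{MS} J. Mallet-Paret and G. R. Sell, {\it Inertial manifolds for reaction diffusion equations in higher space dimensions}, J. Amer. Math. Soc. 1 (1988).

\bibitem{MP} H. Matano and P. Pol\'a\v{c}ik, {\it An entire solution of a bistable parabolic equation on $\R$ with two colliding pulses}, J. Funct. Anal. 272 (2017).

\bibitem{P} P. Pol\'a\v{c}ik, {\it Symmetry properties of positive solutions of parabolic equations on $\R^N$: II. Entire solutions}, Comm. Partial Differential Equations 31 (2006).

\bibitem{R} D. Restrepo, {\it Convergence of semilinear parabolic flows with general initial data}, arXiv:2603.00748.

\bibitem{SHDC} N. J. A. Sloane, R. H. Hardin, T. D. S. Duff and J. H. Conway, {\it Minimal-energy clusters of hard spheres}, Discrete Comput. Geom. 14 (1995).

\bibitem{W} A. J. Wilkie, {\it Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. 9 (1996).

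\bibitem{ZM} S. Zelik and A. Mielke, {\it Multi-pulse evolution and space-time chaos in dissipative systems}, Mem. Amer. Math. Soc. 198 (2009).

\end{thebibliography}

\end{document}
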